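\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}
\DeclareMathOperator{\dist}{dist}

\title{Spherical Asymptotics Below the Lattice Scale \\ for the Rotor-Router Model in $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We locate the boundary of the rotor-router aggregate in $\Z^d$, $d\geq2$, to within a vanishing fraction of one lattice spacing. For the standard model, with all rotors initially aligned, we prove that in almost every direction the cluster of $n=\omega_dr^d$ particles agrees with the ball of radius $r$ centered at $(\frac12,\ldots,\frac12)$ up to a radial error $r^{-\gamma}$, where $\gamma>0$. The two sets differ in $O(r^{d-1-\gamma})$ sites, and the center of mass converges to $(\frac12,\ldots,\frac12)$, as Propp conjectured in the plane. The main step is to show that the final rotors have no drift.
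\end{abstract}

\section{Introduction}

Internal diffusion limited aggregation builds a random subset of $\Z^d$ one site at a time. Each new particle starts at the origin $o$ and performs simple random walk until it finds a vacant site, where it settles. Lawler, Bramson and Griffeath \cite{LBG} proved that the cluster is asymptotically a ball. In the plane, its distance from a disc is at most logarithmic in the radius \cite{JLS}.

Rotor-router aggregation, due to Propp, replaces the random steps by a fixed schedule. Let $d\geq2$ and $m=2d$. Let $e_1,\ldots,e_d$ be the standard basis, and extend this list to one of period $m$ by setting $e_{j+d}=-e_j$. Every site carries a rotor, which initially points along $e_0$. A particle at an occupied site advances the rotor one place in the list and then follows it, so the $k$-th departure from any site is along $e_k$. In the plane this is Propp's original model, with aligned rotors making quarter turns. We write $A_n$ for the set occupied by the first $n$ particles; thus $A_1=\{o\}$, $A_2=\{o,e_1\}$ and $A_3=\{o,e_1,e_2\}$. We define $r$ by $n=\omega_dr^d$, where $\omega_d$ is the volume of the unit ball.

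These clusters are strikingly round. Kleber \cite{Kleber} found that for three million particles in the plane, the outradius and inradius differ by about $1.61$, and Friedrich and Levine \cite{FL} have carried the simulations to $10^{10}$ particles. Levine and Peres \cite{LP05} proved that $A_n$ differs from a ball in $o(n)$ sites, and raised the problem of explaining the near perfect circularity seen in the pictures. They later showed that the inradius \cite{LP09} and the outradius \cite{LP17} are both $r+O(\log r)$, for arbitrary initial rotors. On a cylinder, Priezzhev \cite{Priezzhev} obtained fluctuations of bounded width. Propp \cite{Propp} conjectured that the center of mass of the planar cluster tends to $(\frac12,\frac12)$, and proposed measuring the radii from that point. To detect such a shift one must locate the boundary with an error that tends to zero, without any rescaling.

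Write $B(x,\rho)$ for the open Euclidean ball, $\triangle$ for symmetric difference, and
\[ b=(\tfrac12,\ldots,\tfrac12). \]
Our main result, Theorem~\ref{main}, has the following consequence.

\begin{theorem}\label{intro}
For each $d\geq2$ there is $\gamma>0$ such that the following hold.
\begin{enumerate}
\item[(i)] For almost every unit vector $\nu$ and all $n\geq n_0(\nu)$, every site $x$ within distance $r^{1/4}$ of the ray in direction $\nu$ satisfies
\begin{align*}
|x-b|\leq r-r^{-\gamma}\ &\Longrightarrow\ x\in A_n,\\
|x-b|\geq r+r^{-\gamma}\ &\Longrightarrow\ x\notin A_n.
\end{align*}
\item[(ii)] $\left|A_n\,\triangle\,(B(b,r)\cap\Z^d)\right|=O(r^{d-1-\gamma})$.
\item[(iii)] $\frac1n\sum_{x\in A_n}x=b+O(r^{-\gamma})$.
\end{enumerate}
\end{theorem}

Part (ii) says that the misplaced sites are a vanishing fraction of a single boundary layer; the bound from \cite{LP17} is $O(r^{d-1}\log r)$. Part (iii) proves Propp's conjecture. Theorem~\ref{main} identifies the directions in (i) by a Diophantine condition. It says nothing about the remaining directions, which include the rational ones, so it does not give a uniform bound on the fluctuations. We do not know whether (i) fails in rational directions. Our value of $\gamma$ is very small, and we have not tried to improve it.

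Earlier proofs treat the incomplete last turn of each rotor as an error of size one and unknown sign. To get below the lattice scale we have to show that these errors cancel. The cancellation is visible in the final rotor configuration, and one form of it is easy to state.

\begin{theorem}\label{balance}
For every convex set $\Omega\subset\R^d$ and every $j$, the number of sites of $A_n\cap\Omega$ whose final rotor is $e_j$ differs from the number whose final rotor is $-e_j$ by $O(r^{d-\gamma})$, uniformly in $\Omega$.
\end{theorem}

Theorem~\ref{drift} gives the local version that we need. It shows that the rotors have almost no drift wherever the Hessian of the odometer is far from resonance with the lattice.

The other ingredient is an exact ordering property. Near a Diophantine boundary point, the odometer is a monotone function of depth, up to differences in depth that tend to zero. This resembles the Birkhoff property of minimizers in periodic media \cite{Moser}. We prove it by showing that any violation produces a worse one nearby. The cluster is then locally a half-space, and conservation of particles determines which one.

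\section{Convergence to a Sphere}

For a function $f$ and a vector field $F$ on $\Z^d$ we write
\[ \nabla_if(x)=f(x+e_i)-f(x),\qquad \dv F(x)=\sum_{i=1}^d\big(F_i(x)-F_i(x-e_i)\big), \]
and $\Delta=\dv\nabla$. The gradient and divergence in $\R^d$ are denoted by $D$ and $\Dv$. The only earlier result on the model that we use is \cite[Theorem 4.1]{LP17}: there is $C_0=C_0(d)$ such that, for large $n$ and $h=C_0\log r$,
\begin{equation}\label{log}
B(o,r-h)\cap\Z^d\subset A_n\subset B(o,r+h).
\end{equation}

\begin{theorem}\label{main}
Fix $\kappa\geq d\geq2$ and put $\delta=1/(400d\kappa^2)$. The following holds for all $n\geq n_0(d,\kappa)$. Let $\nu$ be a unit vector such that
\begin{equation}\label{dioph}
|l\cdot\nu|\geq r^{-\delta}|l|^{-\kappa}\qquad\text{for all nonzero }l\in\Z^d,
\end{equation}
and let $x\in\Z^d$ lie within distance $r^{1/4}$ of the ray $\{s\nu:s\geq0\}$. Then $x\in A_n$ if $|x-b|\leq r-r^{-\delta}$, and $x\notin A_n$ if $|x-b|\geq r+r^{-\delta}$.
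\end{theorem}

\begin{remark}
In the plane, every direction whose slope is irrational and not a Liouville number satisfies \eqref{dioph} for some $\kappa$ and all large $n$.
\end{remark}

Throughout this section $n$ is large, $\nu$ satisfies \eqref{dioph}, $y=r\nu$, and all constants depend only on $d$ and $\kappa$. We fix the scales
\[ \eps=r^{-3\delta},\quad K=\eps^{-2},\quad Z=\eps^{-d(2\kappa+8)-1},\quad T=Z\eps^{-4},\quad \tau=T/\eps, \]
\[ L=r^{1/4},\qquad S=r\eps^{2\kappa+6},\qquad M=\log^2r. \]
The value of $\delta$ is chosen so that
\begin{equation}\label{scales}
\tau^{2\kappa+3}/\eps\leq\eps^{-27d\kappa^2}\leq r^{0.21}.
\end{equation}
In particular $K\leq Z\leq T\leq\tau\leq r^{0.03}$ and $S\geq r^{0.97}$.

The \emph{odometer} $u(x)$ is the total number of departures from $x$. For $1\leq j\leq m$, the number of the first $k$ departures that go along $e_j$ is
\[ N_j(k)=\left\lfloor\frac{k-j}m\right\rfloor+1. \]
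We use this formula for all $k\in\Z$. For any $w:\Z^d\to\Z$ and $1\leq i\leq d$, define the net flux
\[ J_i[w](x)=N_i(w(x))-N_{i+d}(w(x+e_i)). \]
In terms of the $m$-periodic function $\varphi(k)=\lfloor k/m\rfloor-k/m$, we have
\begin{equation}\label{flux}
J[w]=-\frac1m\nabla w+b+\theta[w],
\end{equation}
where
\begin{equation}\label{theta}
\theta_i[w](x)=\varphi(w(x)-i)-\varphi(w(x+e_i)-i-d).
\end{equation}
We call $\theta[w]$ the \emph{drift}; its components are bounded by $1$. The constant $b$ appears because each rotor serves $e_i$ half a period before it serves $-e_i$. Writing $\sigma=\one_{A_n}$ and $\theta=\theta[u]$, conservation of particles gives
\begin{equation}\label{conserve}
\dv J[u]=n\one_{\{o\}}-\sigma.
\end{equation}

As in \cite{LP09}, we compare $u$ with a radial function. Let $g$ be the Green function of $\Z^d$ (for $d=2$, minus the potential kernel), normalized by $\Delta g=-m\one_{\{o\}}$. Then
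\begin{equation}\label{green}
g(x)=G(x)+O(|x|^{-d}),
\end{equation}
where $G(x)=\frac{2}{(d-2)\omega_d}|x|^{2-d}$ for $d\geq3$, and $G(x)=-\frac2\pi\log|x|+\text{const}$ for $d=2$ \cite[Chapter 4]{LL}. Put
\[ U=nG-G*\one_{B(o,r)},\qquad \lambda(\xi)=(r/|\xi|)^d,\qquad t(\xi)=\max(r-|\xi|,0). \]
By Newton's theorem, $U$ vanishes outside $B(o,r)$, and $G*\one_{B(o,r)}$ equals $\text{const}-|\xi|^2$ inside. In $B(o,r)\setminus\{o\}$, the inward radial derivative of $U$ is
\begin{equation}\label{slope}
2|\xi|(\lambda-1)\geq 2d\,t(\xi),
\end{equation}
and the Hessian of $U$ is the matrix
\begin{equation}\label{hessian}
H(\xi)=2(1-\lambda)I+m\lambda\,\omega\omega^{\mathsf T},\qquad\omega=\xi/|\xi|,
\end{equation}
of trace $m$. For $|\xi|\geq r/2$, the function $U$ is $C^1$ with bounded second derivatives, and $U\leq Ct^2$.

An error of order $t$ in the odometer corresponds to moving the boundary by a distance of order one. The first part of the proof is to show that the error is smaller than this.

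\begin{prop}\label{odometer}
For all sites $x\in B(y,4L)$,
\[ |u(x)-U(x)|\leq C\eps\,(\tau+t(x))\log^3r. \]
\end{prop}

We begin with a crude estimate. Define $v=u-ng+G*\one_{B(o,r)}$ on $\Z^d$. By \eqref{green},
\begin{equation}\label{uUv}
u-U=v+O(\lambda)\qquad\text{on }\Z^d\setminus\{o\}.
\end{equation}
In particular, $v(x)=O(1)$ for $|x|\geq r+h$. By \eqref{log}, \eqref{flux} and \eqref{conserve},
\begin{equation}\label{poisson}
\Delta v=m\dv\theta\qquad\text{in }B(o,r-h).
\end{equation}

\begin{lemma}\label{lipschitz}
$|\nabla v|\leq CM$ on $\Z^d$.
\end{lemma}

\begin{proof}
The field $\theta+b=J[u]+\nabla u/m$ is bounded and vanishes outside $B(o,2r)$. We have $\Delta u=mf$, where $f=\sigma-n\one_{\{o\}}+\dv(\theta+b)$. Since $f$ has finite support and total sum zero, $u+g*f$ is discrete harmonic and tends to zero at infinity. It therefore vanishes, and
\[ v=G*\one_{B(o,r)}-g*\sigma-g*\dv(\theta+b). \]
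By \eqref{green}, the second differences of $g$ at $x$ are $O((1+|x|)^{-d})$. The same bound holds for the difference between $\nabla_ig(x)$ and the integral of $D_iG$ over the unit cube centered at $x$. Summing these errors over a ball of radius $2r$ gives $O(\log r)$. Moreover, $G*\one_{B(o,r)}$ has bounded second derivatives. Hence
\[ \nabla_iv(x)=\int D_iG(x-\xi)\,(\one_{B(o,r)}-\one_{A_n^\Box})(\xi)\,d\xi+O(\log r), \]
where $A_n^\Box=A_n+[-\frac12,\frac12]^d$. By \eqref{log}, the integrand is supported in a shell of radius $r$ and width $O(h)$. This shell meets any ball of radius $\rho$ in volume $O(\min(\rho^d,h\rho^{d-1},hr^{d-1}))$. Since $|DG(\xi)|\leq C|\xi|^{1-d}$, summing over dyadic $\rho$ shows that the integral is $O(h\log r)$.
\end{proof}

Call a symmetric matrix $H$ \emph{$(K,Z)$-nonresonant} if
\begin{equation}\label{nonres}
\dist(Hl/m,\Z^d)\geq1/Z\qquad\text{for all }l\in\Z^d\text{ with }0<|l|\leq K.
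\end{equation}
Call a point $\xi\in B(o,r)\setminus\{o\}$ \emph{resonant} if $H(\xi)$ fails this condition.

\begin{lemma}\label{resonance}
The set of resonant points has volume at most $Cr^dK^d/Z$ and does not meet $B(y,S)$. Moreover, the matrix $m\nu\nu^{\mathsf T}$ is $(K,Z)$-nonresonant.
\end{lemma}

\begin{proof}
Fix $l\neq0$ and the radius $|\xi|$, and put $\hat l=l/|l|$. Write $\omega=(\cos\alpha)\hat l+(\sin\alpha)\omega'$, where $0\leq\alpha\leq\pi$ and $\omega'$ is a unit vector orthogonal to $l$. If $\omega$ is uniform on the sphere, then $\alpha$ is independent of $\omega'$ and has bounded density. By \eqref{hessian},
\[ \frac{H(\xi)l}m=\frac{(1-\lambda)l}d+\frac{\lambda|l|}2\left(\hat l+(\cos2\alpha)\hat l+(\sin2\alpha)\omega'\right). \]
As $\alpha$ varies, this point moves at constant speed once around a circle of radius at least $\frac12$. The fraction of such a circle within distance $1/Z$ of $\Z^d$ is $O(1/Z)$. Summing over $|l|\leq K$ and integrating over the radius gives the volume bound.

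Now let $0<|l|\leq K$, and suppose that $k\in\Z^d$ is at distance $\rho<\frac12$ from $(l\cdot\nu)\nu$. If $k=0$, then $\rho\geq\eps K^{-\kappa}$ by \eqref{dioph}. Otherwise $|l\cdot\nu|\geq\frac12$, and there is a nonzero $l'\in\Z^d$ orthogonal to $k$ with $|l'|\leq|k|\leq2K$. Then
\[ \tfrac12\eps(2K)^{-\kappa}\leq|l\cdot\nu|\,|l'\cdot\nu|=|l'\cdot((l\cdot\nu)\nu-k)|\leq2K\rho. \]
In all cases $\dist((l\cdot\nu)\nu,\Z^d)\geq c\eps^{2\kappa+3}$. For $\xi\in B(y,S)\cap B(o,r)$, the vector $H(\xi)l/m$ is within $CKS/r=C\eps^{2\kappa+4}$ of $(l\cdot\nu)\nu$. The remaining claims follow, since $1/Z\leq\eps^{2\kappa+4}$.
\end{proof}

Fix a smooth even function $\chi\geq0$, supported in the unit ball, with integral $1$. Let $\chi_T$ be the convolution of $T^{-d}\chi(\cdot/T)$ with the indicator of $[-\frac12,\frac12]^d$. For a function $f$ on $\Z^d$ define
\begin{equation}\label{bar}
\bar f(\xi)=\sum_{x\in\Z^d}\chi_T(\xi-x)f(x),\qquad\xi\in\R^d.
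\end{equation}
The weights sum to $1$ for every $\xi$, and their derivatives of order $j$ are $O(T^{-d-j})$. So Lemma~\ref{lipschitz} gives
\begin{equation}\label{smooth}
|\bar v-v|\leq CMT\ \text{ on }\Z^d,\qquad|D^2\bar v|\leq CM/T,\qquad|D\bar\theta|\leq C/T.
\end{equation}
The next lemma is the only place where we use Section~3.

\begin{lemma}\label{smalldrift}
If $\xi$ is not resonant and $T^2\leq|\xi|\leq r-3T$, then $|\bar\theta(\xi)|\leq C\lambda(\xi)M\eps$.
\end{lemma}

\begin{proof}
Let $x$ be a site nearest to $\xi$, and let $Q$ be the second order Taylor polynomial of $U$ at $\xi$. In $B(x,2T)$ we have $\dv J[u]=-1$, by \eqref{log} and \eqref{conserve}. In this ball $\lambda$ is comparable to $\lambda(\xi)$, and the third derivatives of $U$ are $O(\lambda/|\xi|)$, so $|D(U-Q)|\leq C\lambda T^2/|\xi|\leq C\lambda$. By \eqref{uUv} and Lemma~\ref{lipschitz}, $u-Q$ is therefore Lipschitz with constant $C\lambda(\xi)M$ on the sites of the ball. Theorem~\ref{drift} bounds $\bar\theta(x)$, and $\bar\theta(\xi)=\bar\theta(x)+O(1/T)$.
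\end{proof}

\begin{proof}[Proof of Proposition~\ref{odometer}]
By \eqref{uUv} it is enough to bound $v(x)$. Let $B'=B(o,r-3T)$. Since $v=O(1)$ outside $B(o,r+h)$, Lemma~\ref{lipschitz} shows that $v$ and $\bar v$ are $O(MT)=O(\eps\tau\log^2r)$ outside $B'$. So we may assume $x\in B'$, and by \eqref{smooth} we may replace $v(x)$ by $\bar v(x)$. Write $t=t(x)$.

Put $E=\nabla\bar v-m\bar\theta$, with the difference operators now acting on functions on $\R^d$. By \eqref{poisson} we have $\dv E=0$ in $B'$. Define
\[ F_i(\xi)=D_i\bar v(\xi)-\int_0^1E_i(\xi-se_i)\,ds. \]
Then $\Dv D\bar v=\Dv F$ in $B'$, and $F=m\bar\theta+O(M/T)$ by \eqref{smooth}. Thus $F$ is bounded, and $|F|\leq C\lambda M\eps$ at the points covered by Lemma~\ref{smalldrift}. The explicit formula for the Dirichlet Green function $\mathcal G$ of $B'$ gives
\[ |D_\xi\mathcal G(x,\xi)|\leq C\min\left(|x-\xi|^{1-d},\ t|x-\xi|^{-d}\right). \]
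Green's representation formula and the maximum principle yield
\[ |\bar v(x)|\leq CMT+\int_{B'}|D_\xi\mathcal G(x,\xi)|\,|F(\xi)|\,d\xi. \]

We split the integral into four parts. The nonresonant points with $|\xi|\geq r/2$ contribute $O(M\eps t\log r)$. The nonresonant points with $T^2\leq|\xi|<r/2$ contribute at most
\[ Ctr^{-d}M\eps\int_{T^2\leq|\xi|<r/2}\lambda\,d\xi=O(M\eps t\log r). \]
The ball $B(o,T^2)$ contributes $O(tr^{-d}T^{2d})=O(\eps t)$. Finally, by Lemma~\ref{resonance} the resonant points are at distance at least $S/2$ from $x$, and they contribute at most $CtS^{-d}r^dK^d/Z=C\eps t$.
\end{proof}

We turn to the ordering property. The first lemma is a form of the last-exit argument in \cite[Section 3]{FL}.

\begin{lemma}\label{component}
For every $z\in\Z^d$, each connected component of the set $\{x:u(x)>u(x+z)\}$ contains the origin.
\end{lemma}

\begin{proof}
Write $u_z=u(\cdot+z)$, and suppose that a component $V$ does not contain $o$. Since $u>0$ on $V$, the set $V$ is finite and occupied. By \eqref{conserve}, $\dv J[u]=-1\leq\dv J[u_z]$ on $V$. So the net flux out of $V$ for $u$ is at most that for $u_z$.

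On the other hand, $u>u_z$ on $V$, and $u\leq u_z$ at the neighbors of $V$ outside it. The $N_j$ are nondecreasing, so along each boundary edge the net outward flux for $u$ is at least that for $u_z$. Consider the last departure from a site of $V$ during the growth of $A_n$, and let $x$ be that site. This step must leave $V$, since a particle arriving at a site of $V$ either departs again or settles there before the site has had any departures. It is the $u(x)$-th departure from $x$, and $u_z(x)<u(x)$. The inequality on its edge is therefore strict, a contradiction.
\end{proof}

\begin{lemma}\label{order}
If $x,x'\in B(y,3L)$ are sites with $(x-x')\cdot\nu\geq\sqrt\eps$, then $u(x)\leq u(x')$.
\end{lemma}

\begin{proof}
Call a pair $(x,x')$ of sites in $B(y,4L)$ an \emph{inversion} if $u(x)>u(x')$ and its \emph{gap} $(x-x')\cdot\nu$ is at least $\sqrt\eps$. We first show that inversions stay near the boundary. We have
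\begin{equation}\label{flat}
|\xi|=\xi\cdot\nu+O(r^{-1/2})\qquad\text{for }\xi\in B(y,4L),
\end{equation}
so an inversion has $|x'|\leq|x|-\frac12\sqrt\eps$. Suppose that $t(x')\geq\tau$. Then \eqref{slope} gives $U(x')-U(x)\geq\sqrt\eps\,t(x')$. By Proposition~\ref{odometer}, $u-U$ is $O(\eps\,t(x')\log^3r)$ at both sites, so $u(x')>u(x)$, which is impossible. Hence $t(x)\leq t(x')<\tau$. Also $|x|<r+h$, because $u(x)>0$. Using Proposition~\ref{odometer} once more, we conclude that every inversion satisfies
\begin{equation}\label{inversion}
(x-x')\cdot\nu\leq2\tau,\qquad1\leq u(x)\leq R,
\end{equation}
for a fixed integer $R=O(\tau^2)$.

Now let $(x,x')$ be an inversion with both sites in $B(y,4L-R)$, and put $z=x'-x$. By Lemma~\ref{component} there is a nearest neighbor path of distinct sites $x=x_0,x_1,\ldots,x_R$ with $u(x_i)>u(x_i+z)$ for all $i$. Each pair $(x_i,x_i+z)$ is an inversion, so by \eqref{inversion} there are $i\neq j$ with $u(x_i)=u(x_j)$. By \eqref{dioph}, after exchanging $i$ and $j$ if necessary,
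\[ (x_i-x_j)\cdot\nu\geq\eps R^{-\kappa}. \]
Since $u(x_i)=u(x_j)>u(x_j+z)$, the pair $(x_i,x_j+z)$ is an inversion. Its gap exceeds that of $(x,x')$ by at least $\eps R^{-\kappa}$, and each of its sites is within distance $R$ of the corresponding site of $(x,x')$.

Suppose there were an inversion in $B(y,3L)$, and repeat this step $\lceil2\tau R^\kappa/\eps\rceil$ times. The total displacement is $O(\tau^{2\kappa+3}/\eps)$, which is less than $L/2$ by \eqref{scales}, so every step is allowed. The final gap exceeds $2\tau$, contradicting \eqref{inversion}.
\end{proof}

Lemma~\ref{order} will show that the cluster is nearly a half-space in $B(y,2L)$. To find its position we count sites in two ways. Fix a smooth function $0\leq\psi_0\leq1$, supported in $B(o,1)$ and equal to $1$ on $B(o,\frac12)$. Put
\[ \psi(\xi)=\psi_0\left(\frac{\xi-y}L\right),\qquad P(s)=\int_{\xi\cdot\nu<s}\psi(\xi)\,d\xi. \]
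Then $0\leq P'\leq CL^{d-1}$ everywhere, and $P'(s)\geq cL^{d-1}$ for $|s-r|\leq L/4$.

\begin{lemma}\label{mass}
$\sum_{x\in A_n}\psi(x)=P(r+b\cdot\nu)+O(\eps L^{d-1}\log^3r)$.
\end{lemma}

\begin{proof}
Multiply \eqref{conserve} by $\psi$ and sum by parts. By \eqref{flux},
\begin{equation}\label{parts}
\sum_{x\in A_n}\psi(x)=\frac1m\sum_xu\,\Delta\psi+\sum_x(\theta+b)\cdot\nabla\psi.
\end{equation}
By Proposition~\ref{odometer}, replacing $u$ by $U$ costs $O(\eps L^{d-1}\log^3r)$. On $B(y,2L)$ we have $U=O(L^2)$ and $\Delta\psi=\Dv D\psi+O(L^{-4})$, and the function $U\Dv D\psi$ is $C^1$ with second derivatives $O(L^{-2})$. The midpoint rule and integration by parts give
\[ \frac1m\sum_xU\Delta\psi=\frac1m\int U\Dv D\psi+O(L^{d-2})=\int_{B(o,r)}\psi+O(L^{d-2}). \]

The last sum in \eqref{parts} equals $\int(\bar\theta+b)\cdot D\psi+O(TL^{d-2})$. The field $\bar\theta+b$ is bounded and vanishes for $|\xi|\geq r+3T$. By Lemmas~\ref{resonance} and~\ref{smalldrift}, it equals $b+O(M\eps)$ on $B(y,L)\cap B(o,r-3T)$. Since $T\leq\eps L$, we obtain
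\[ \sum_{x\in A_n}\psi(x)=\int_{B(o,r)}(\psi+b\cdot D\psi)+O(\eps L^{d-1}\log^3r). \]
The integrand is $\psi(\xi+b)+O(L^{-2})$. By \eqref{flat}, replacing $B(o,r)$ by the half-space $\{\xi\cdot\nu<r\}$ costs $O(r^{-1/2}L^{d-1})$. The lemma follows.
\end{proof}

\begin{lemma}\label{count}
Uniformly in $s$, we have $\sum_{x\in\Z^d,\,x\cdot\nu<s}\psi(x)=P(s)+O(\eps L^{d-1})$.
\end{lemma}

\begin{proof}
Let $\beta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $\Phi_s(\xi)=\psi(\xi)\beta((s-\xi\cdot\nu)/\eps)$. The sum in the lemma lies between $\sum\Phi_s$ and $\sum\Phi_{s+\eps}$, and $\int\Phi_s=P(s)+O(\eps L^{d-1})$. By Poisson summation it suffices to show that $\sum_{l\neq0}|\widehat\Phi_s(l)|=O(1)$.

Write $l^\perp=l-(l\cdot\nu)\nu$. Derivatives of $\Phi_s$ of order $N$ are $O(L^{-N})$ in directions orthogonal to $\nu$, and $O(\eps^{-N})$ in direction $\nu$. Therefore
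\[ |\widehat\Phi_s(l)|\leq C_NL^d\max(L|l^\perp|,\eps|l\cdot\nu|)^{-N}. \]
If $0<|l|\leq K$, then $|l^\perp|\geq1/Z$ by the last assertion of Lemma~\ref{resonance}, so the maximum is at least $L/Z\geq K$. If $|l|>K$, it is at least $\frac12\eps|l|\geq\frac12|l|^{1/2}$. For $N>2d$ the sum is thus at most $C_NL^dK^{d-N/2}$. This is bounded for large $N$, because $K$ is a fixed positive power of $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By \eqref{log} we need only consider sites with $||x|-r|\leq h$. Those within distance $L$ of the ray lie in $B(y,2L)$.

A site $x\neq o$ is occupied if and only if some particle enters it, that is, if and only if $\sum_{j=1}^mN_j(u(x-e_j))\geq1$. Apply Lemma~\ref{order} to the pairs $(x-e_j,x'-e_j)$. We find that for sites $x,x'\in B(y,2L)$,
\[ x\in A_n\ \text{ and }\ (x-x')\cdot\nu\geq\sqrt\eps\quad\Longrightarrow\quad x'\in A_n. \]
Let $s$ be the minimum of $x\cdot\nu$ over the vacant sites of $B(y,2L)$. Then $s=r+O(h)$ by \eqref{log}, and within $B(y,2L)$ we have
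\begin{equation}\label{sandwich}
\{x\in\Z^d:x\cdot\nu<s\}\subset A_n\subset\{x\in\Z^d:x\cdot\nu<s+\sqrt\eps\}.
\end{equation}
Sum $\psi$ over these three sets. Lemmas~\ref{mass} and~\ref{count} give
\[ P(s)-C\eps L^{d-1}\log^3r\leq P(r+b\cdot\nu)\leq P(s+\sqrt\eps)+C\eps L^{d-1}\log^3r. \]
The lower bound on $P'$ now implies $|s-r-b\cdot\nu|\leq2\sqrt\eps$. By \eqref{flat}, $|x-b|=x\cdot\nu-b\cdot\nu+O(r^{-1/2})$ in $B(y,2L)$. Since $\sqrt\eps=r^{-3\delta/2}$, the theorem follows from \eqref{sandwich}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro}]
Take $\kappa=d$ and $\gamma=\delta/2=1/(800d^3)$. The unit vectors violating \eqref{dioph} form a set of measure at most
\[ C\sum_{l\neq0}r^{-\delta}|l|^{-d-1}=O(r^{-\delta}). \]
These sets decrease as $r$ grows, which proves (i).

For (ii), every site $x$ in the symmetric difference has $||x|-r|\leq h$. Suppose that the unit cube centered at $x$ contains no point whose direction satisfies \eqref{dioph}. Then the cube lies in a fixed set of volume $O(r^{d-1-\delta}h)$, which bounds the number of such sites. All other sites in the symmetric difference satisfy $||x-b|-r|<r^{-\delta}$, by Theorem~\ref{main}. There are $O(r^{d-1-\delta})$ of these, by the classical estimate \cite{Hlawka}
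\[ |B(b,\rho)\cap\Z^d|=\omega_d\rho^d+O(\rho^{d-2+2/(d+1)}). \]

For (iii), the set $B(b,r)\cap\Z^d$ is invariant under $x\mapsto2b-x$, so the sum of $x-b$ over it is zero. By (ii), the sum of $x-b$ over $A_n$ is $O(r^{d-\gamma})$.
\end{proof}

\begin{remark}
By Lemma~\ref{count} and \eqref{sandwich}, there are both occupied and vacant sites near $y$ at distance $r+b\cdot\nu+o(1)$ from the origin. Taking $\nu$ close to $\pm b/|b|$, we see that the outradius and inradius about the origin differ by at least $\sqrt d-o(1)$. In the plane this accounts for $1.41$ of the $1.61$ reported in \cite{Kleber}.
\end{remark}

\section{Vanishing of the Drift}

This section concerns arbitrary integer-valued solutions of the conservation law $\dv J[w]=-1$, and its constants depend only on $d$. Let $\eps>0$ be sufficiently small in terms of $d$, let $Z\geq1$ and $\Lambda\geq1$, and put $K=\eps^{-2}$ and $T=Z\eps^{-4}$. Bars denote the average \eqref{bar} at scale $T$.

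\begin{theorem}\label{drift}
Let $w:\Z^d\to\Z$, and let $Q$ be a quadratic polynomial whose Hessian $H$ has trace $m$ and is $(K,Z)$-nonresonant. Suppose that on $B(o,2T)\cap\Z^d$ we have $\dv J[w]=-1$ and $w-Q$ is Lipschitz with constant $\Lambda$. Then
\[ \big|\overline{\theta[w]}(o)\big|\leq C\Lambda\eps. \]
\end{theorem}

Some arithmetic hypothesis is needed. The function $w(x)=\frac m2x_1(x_1+1)$ solves the equation and is everywhere divisible by $m$, so its drift is identically $-b$.

Classifying integer-valued odometers by the Hessians of their quadratic approximations is an idea from the theory of the abelian sandpile \cite{PS}. The tools we combine with it come from nonlinear PDE: Minty's monotonicity method \cite{Minty}, Kruzhkov's doubling of variables \cite{Kruzhkov}, and the div-curl lemma of Murat and Tartar \cite{Murat}.

The proof has three parts. The flux is a monotone function of the odometer (Lemma~\ref{monotone}). When $H$ is nonresonant, translating a solution and adding an integer linear function changes its slope by an almost arbitrary vector, without affecting its drift (Lemma~\ref{dense}). These two facts force any two solutions with the same Hessian to have nearly the same average drift (Proposition~\ref{same}). Finally, a point reflection preserves the Hessian and reverses the drift.

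It is convenient to put
\[ a[w]=m(b-J[w])=\nabla w-m\theta[w], \]
so that the equation reads $\dv a[w]=m$.

\begin{lemma}\label{monotone}
Let $w,\tilde w:\Z^d\to\Z$ and $W=\lfloor(w-\tilde w)/m\rfloor$. Then $(a[w]-a[\tilde w])\cdot\nabla W\geq0$ at every site.
\end{lemma}

\begin{proof}
Each $N_j$ is nondecreasing and satisfies $N_j(k+m)=N_j(k)+1$. Hence $N_j(w)-N_j(\tilde w)$ equals $W$ or $W+1$ at every site. It follows that $J_i[w]-J_i[\tilde w]$ differs from $-\nabla_iW$ by at most $1$. As $\nabla_iW$ is an integer,
\[ (J_i[w]-J_i[\tilde w])\,\nabla_iW\leq-|\nabla_iW|^2+|\nabla_iW|\leq0.\qedhere \]
\end{proof}

\begin{lemma}\label{divcurl}
Suppose that $\zeta$ has finite support and $\dv F=0$ on this support. Then for any function $p$,
\[ \Big|\sum_x\zeta\,F\cdot\nabla p\Big|\leq C\sup|F|\,\sup|p|\,\sum_x|\nabla\zeta|, \]
where the suprema are over the sites within distance $1$ of the support of $\zeta$.
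\end{lemma}

\begin{proof}
We have $\sum F\cdot\nabla(\zeta p)=-\sum\zeta p\dv F=0$, and $\nabla_i(\zeta p)=\zeta\nabla_ip+p(\cdot+e_i)\nabla_i\zeta$.
\end{proof}

\begin{lemma}\label{dense}
If $H$ is $(K,Z)$-nonresonant, then for every $q\in\R^d$ there are $z,k\in\Z^d$ with $|z|\leq CZ$ and $|Hz+mk-q|\leq C/K$.
\end{lemma}

\begin{proof}
We use the transference theorem \cite{Banaszczyk}: if the dual of a lattice in $\R^N$ has no nonzero vector of length less than $1$, then every point of $\R^N$ is within distance $N/2$ of the lattice. The lattices
\[ \left\{\left(z/Z,\ K(Hz/m+k)\right):z,k\in\Z^d\right\}\quad\text{and}\quad\left\{\left(Z(l'-Hl/m),\ l/K\right):l,l'\in\Z^d\right\} \]
are dual in $\R^{2d}$, since $H$ is symmetric. By \eqref{nonres}, the second has no nonzero vector of length less than $1$. So the point $(0,Kq/m)$ is within distance $d$ of the first.
\end{proof}

\begin{prop}\label{same}
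Suppose that $(w,Q)$ and $(w',Q')$ both satisfy the hypotheses of Theorem~\ref{drift}, with the same Hessian $H$. Then
\[ \big|\overline{\theta[w]}(o)-\overline{\theta[w']}(o)\big|\leq C\Lambda\eps. \]
\end{prop}

\begin{proof}
Put
\[ p=w-Q,\qquad f=a[w]-\nabla Q=\nabla p-m\theta[w], \]
and define $p'$ and $f'$ in the same way. Let $s=Z\eps^{-2}$, so that $Z/s=s/T=1/K=\eps^2$. Every site used below lies within distance $T+O(s)<2T-1$ of the origin. At such sites $f$ and $f'$ are divergence free, because $\Delta Q=\Delta Q'=m$, and all of $f,f',\nabla p,\nabla p'$ are $O(\Lambda)$.

Let $\eta$ be the restriction of $\chi_s$ to $\Z^d$. It has total mass $1$, is supported in $B(o,2s)$, and satisfies $\eta\leq Cs^{-d}$ and $|\nabla\eta|\leq Cs^{-d-1}$. Fix a site $c$ with $\chi_T(c)>0$. Write $\eta_c=\eta(\cdot-c)$ and $\langle F\rangle_c=\sum_x\eta_c(x)F(x)$. For $z\in\Z^d$ and $q\in\R^d$ with $|q|=O(\Lambda)$, define
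\[ I(z,q)=\sum_x\eta_c(x)\eta_c(x+z)\,\big(f(x)-f'(x+z)-q\big)\cdot\big(\nabla p(x)-\nabla p'(x+z)-q\big). \]
This vanishes for $|z|>4s$.

\medskip\noindent\emph{Step 1: a lower bound for special pairs.} The vector $q_0=\nabla Q'-\nabla Q$ is constant. Suppose that $q=q_0+Hz+mk$ for some $k\in\Z^d$, and put
\[ \tilde w(x)=w'(x+z)+m\,k\cdot x. \]
Since $\varphi$ has period $m$, we have $a[\tilde w](x)=a[w'](x+z)+mk$. The two factors in $I(z,q)$ are therefore $F=a[w]-a[\tilde w]$ and $\nabla(w-\tilde w)$. Write $w-\tilde w=mW+\rho$, where $W$ is an integer and $0\leq\rho<m$. Let $\zeta(x)=\eta_c(x)\eta_c(x+z)$, and note that $\sum|\nabla\zeta|\leq Cs^{-d-1}$. Lemmas~\ref{monotone} and~\ref{divcurl} give
\begin{equation}\label{special}
I(z,q)\geq\sum_x\zeta\,F\cdot\nabla\rho\geq-C\Lambda s^{-d-1}.
\end{equation}

\medskip\noindent\emph{Step 2: a lower bound for all pairs.} We claim that
\begin{equation}\label{lip}
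|I(z,q)-I(z',q')|\leq C\Lambda^2s^{-d}\left(\frac{|z-z'|}s+|q-q'|\right).
\end{equation}
The dependence on $q$ is clear. For the dependence on $z$, expand $I$ into four sums, pairing one of the fields $f-q$ and $-f'$ with the gradient of one of the functions $p-q\cdot x$ and $-p'$. After a translation of the summation variable, each sum has the form
\[ \sum_x\eta_c(x)\eta_c(x\pm z)\,F(x)\cdot\nabla\tilde p(x^*), \]
where $x^*$ is $x$ or $x\pm z$, the field $F$ is divergence free, and $F$ and $\nabla\tilde p$ are $O(\Lambda)$. Change $z$ by a unit vector. The weight changes by $O(s^{-2d-1})$ at $O(s^d)$ sites, which changes the sum by $O(\Lambda^2s^{-d-1})$. The function $x\mapsto\tilde p(x^*)$ changes by $O(\Lambda)$, and by Lemma~\ref{divcurl} this also changes the sum by $O(\Lambda^2s^{-d-1})$. This proves \eqref{lip}.

Given any $(z,q)$, apply Lemma~\ref{dense} to the vector $q-q_0-Hz$. We obtain a pair $(z',q')$ of the form treated in Step 1, with $|z-z'|\leq CZ$ and $|q-q'|\leq C/K$. By \eqref{special} and \eqref{lip},
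\begin{equation}\label{all}
I(z,q)\geq-C\Lambda^2\eps^2s^{-d}.
\end{equation}

\medskip\noindent\emph{Step 3: summing over $z$.} Under this summation, $x$ and $x+z$ become independent samples from $\eta_c$. Write
\[ \Gamma(c)=\langle f\cdot\nabla p\rangle_c-\langle f\rangle_c\cdot\langle\nabla p\rangle_c, \]
and define $\Gamma'(c)$ in the same way from $f'$ and $p'$. Then
\[ \sum_zI(z,q)=\Gamma(c)+\Gamma'(c)+\big(\langle f-f'\rangle_c-q\big)\cdot\big(\langle\nabla p-\nabla p'\rangle_c-q\big). \]
The two averages in the last term differ by $m\langle\theta[w]-\theta[w']\rangle_c$. Choose $q$ to be their midpoint, which is $O(\Lambda)$. By \eqref{all},
\begin{equation}\label{minty}
\frac{m^2}4\big|\langle\theta[w]-\theta[w']\rangle_c\big|^2\leq\Gamma(c)+\Gamma'(c)+C\Lambda^2\eps^2.
\end{equation}

\medskip\noindent\emph{Step 4: averaging over $c$.} We have
\[ \sum_c\chi_T(c)\Gamma(c)=\sum_{|z|\leq4s}\sum_x\zeta_z(x)\,f(x)\cdot\nabla\big(p-p(\cdot+z)\big)(x), \]
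where
\[ \zeta_z(x)=\sum_{x'}\chi_T(x-x')\,\eta(x')\eta(x'+z). \]
These weights satisfy $\sum_z\sum_x|\nabla\zeta_z|\leq\sum_x|\nabla\chi_T|\leq C/T$, and $|p-p(\cdot+z)|\leq C\Lambda s$. By Lemma~\ref{divcurl}, the average of $\Gamma$ is $O(\Lambda^2s/T)=O(\Lambda^2\eps^2)$. The same holds for $\Gamma'$. Averaging \eqref{minty} and using Jensen's inequality, we find
\[ \Big|\sum_c\chi_T(c)\,\langle\theta[w]-\theta[w']\rangle_c\Big|\leq C\Lambda\eps. \]
The weights $\chi_T*\eta$ and $\chi_T$ differ by $O(s/T)$ in $\ell^1(\Z^d)$, and the drift is bounded. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{drift}]
Put $w'(x)=w(-x)+d$ and $Q'(x)=Q(-x)+d$. Since $\varphi$ has period $2d$, formula \eqref{theta} gives
\[ \theta_i[w'](x)=\varphi(w(-x)-i-d)-\varphi(w(-x-e_i)-i)=-\theta_i[w](-x-e_i). \]
Also $\nabla_iw'(x)=-\nabla_iw(-x-e_i)$. Hence $a_i[w'](x)=-a_i[w](-x-e_i)$, and $\dv a[w'](x)=\dv a[w](-x)$. So $(w',Q')$ satisfies the hypotheses, with the same Hessian. Since $\chi_T$ is even,
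\[ \overline{\theta[w']}(o)=-\overline{\theta[w]}(o)+O(1/T). \]
The theorem now follows from Proposition~\ref{same}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{balance}]
We return to the scales of Section~2, with $\kappa=d$. Lemma~\ref{smalldrift} and the volume bound in Lemma~\ref{resonance}, neither of which involves $\nu$, give
\[ \int_{B(o,r-3T)}|\bar\theta|\leq C\left(T^{2d}+r^dK^d/Z+r^dM\eps\log r\right)=O(r^{d-\gamma}). \]
Let $\Omega'=\Omega\cap B(o,r-3T)$. By convexity, the points within distance $2T$ of the boundary of $\Omega'$ have volume $O(Tr^{d-1})$. The sum of $\theta$ over the sites of $\Omega'$ therefore differs from $\int_{\Omega'}\bar\theta$ by $O(Tr^{d-1})$, and so is $O(r^{d-\gamma})$.

For $j\in\Z$ put $\Theta_j(x)=\varphi(u(x)-j)-\varphi(u(x)-j-d)$. This equals $\frac12$ if $u(x)$ is congruent modulo $m$ to one of $j,\ldots,j+d-1$, and $-\frac12$ otherwise. For $1\leq i\leq d$, the difference $\Theta_i-\theta_i$ is $\nabla_i$ of a bounded function, so its sum over $\Omega'$ telescopes to $O(r^{d-1})$. By \eqref{log}, the sets $A_n\cap\Omega$ and $\Z^d\cap\Omega'$ differ in $O(Tr^{d-1})$ sites. Since $\Theta_{j+d}=-\Theta_j$, we conclude that $\sum_{A_n\cap\Omega}\Theta_j=O(r^{d-\gamma})$ for every $j$. The final rotor at $x$ is $e_{u(x)}$, and
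\[ \Theta_j(x)-\Theta_{j+1}(x)=\one\{e_{u(x)}=e_j\}-\one\{e_{u(x)}=-e_j\}.\qedhere \]
\end{proof}

\end{document}
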